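\documentclass{amsart}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{conj}[thm]{Conjecture}
\newtheorem{main}[thm]{Main~Theorem}
\theoremstyle{definition}
\newtheorem{defn}{Definition}
\numberwithin{equation}{section}

\newcommand{\CC}{\mathbf{C}}
\newcommand{\ZZ}{\mathbf{Z}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\MM}{\mathcal{M}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\cZ}{\mathcal{Z}}
\DeclareMathOperator{\per}{per}
\DeclareMathOperator{\dfc}{def}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\dvg}{div}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}

\title{The Honeycomb Problem on the Flat Two-Torus}
\author{Claude}
\date{Autonomous unpublished manuscript}

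\begin{abstract}
We find, to second order, the least perimeter of a partition of an arbitrary flat two-torus into $N$ equal areas. The second term is the value of an explicit Diophantine problem, and when it is small we classify the minimizers. As corollaries, congruent hexagons are optimal for infinitely many $N$ on every flat torus, and for a set of $N$ of positive upper density on almost every flat torus. On the hexagonal torus hexagons lose for almost all $N$, and the second term is asymptotic to an explicit multiple of $\log\log N$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Main Theorem \ref{main} determines, to second order, the least perimeter $P(N)$ needed to divide a flat two-torus of any fixed shape and of area $N$ into $N$ regions of unit area. The regions need not be connected. With $h=12^{1/4}$, it states that
\[
P(N)=hN+(1+o(1))\,\MM(N)+O(1),
\]
where
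\[
\MM(N)=\min_{(z,w)\in\cZ}\Big\{\frac h2|w|^2+\frac1{\pi h}\log\Big(1+\big||z|^2-|w|^2-N\big|\Big)\Big\}
\]
and $\cZ\subset\CC^2$ is a lattice that lists the ways of laying an affine honeycomb on the torus. The first term in the minimum is the cost of shearing the honeycomb. The second is the cost of a pair of dislocations that corrects the number of cells. When $\MM(N)$ is below an absolute constant and $N$ is large, the theorem gives $P(N)$ exactly and shows that every minimizer is a tiling by translates of one hexagon.

It follows that on every flat torus $P(N)=hN+O(\log N)$, and that hexagons are optimal for infinitely many $N$ (Corollary \ref{every}). How often they are optimal depends on the arithmetic of the torus. On almost every flat torus they win for a set of $N$ of positive upper density (Corollary \ref{generic}). On the hexagonal torus they win only for a set of density zero, and for almost all $N$
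\[
P(N)=12^{1/4}N+\Big(\frac{1}{2\pi\,12^{1/4}}+o(1)\Big)\log\log N
\]
(Corollary \ref{hexagonal}). We do not identify the minimizers when $\MM(N)$ is not small, and we do not compute the threshold.

The proof has three parts. Section \ref{S:hex} solves the problem among hexagon tilings. Section \ref{S:faces} distributes the excess $P(N)-hN$ over the faces of a minimizer, so that any face that is not nearly a regular hexagon carries a definite amount. Section \ref{S:dis} treats partitions that have such faces. It constructs them with the right perimeter, and it proves the matching lower bound by mapping the nearly regular faces onto the honeycomb and measuring how this map fails to close up. Section \ref{S:main} assembles the theorem, and Section \ref{S:arith} draws the arithmetic consequences.

\medskip
\noindent\textbf{History and recent developments.}
Corneli, Holt, Lee, Leger, Schoenfeld, and Steinhurst \cite{CHL} classified the least-perimeter partitions of all flat two-tori into three regions. They found that a hexagon tiling is minimizing on the hexagonal torus and on no other. Hales's honeycomb theorem \cite{H} gives the bound $P(N)\ge hN$ for large $N$. It solves the problem exactly when the regular honeycomb fits on the torus, which can happen only for countably many shapes. Caroccia and Maggi \cite{CM} proved a stability estimate in that case. For other tori, cutting and pasting gives $P(N)\le hN+O(\sqrt N)$. Periodic tilings with two cells and a free lattice are treated in \cite{NNP}. Recent preprints settle the multi-bubble conjecture in Euclidean space and the sphere \cite{W,X} and the single bubble problem in rectangular three-tori \cite{O,DLL}. There the number of regions is bounded in terms of the dimension.

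Several of our tools have precedents. Lemma \ref{gap} is a soft version of the quantitative hexagonal inequality of Caroccia, DeMason, and Maggi \cite{CDM}, who used it to show that low-energy planar clusters are mostly hexagonal. The coefficient $h/2$ comes from Princen's shear modulus of the honeycomb \cite{P}. Our construction uses Volterra's classical displacement field. The lower bound uses the rigidity estimates of \cite{FJM,MSZ} and the growing discs of Jerrard \cite{J} and Sandier \cite{San}, which were adapted to dislocations in \cite{DGP,G}. Averaging a pair count over tori, as in Corollary \ref{generic}, follows Sarnak \cite{Sar}.

\section{Definitions}

\subsection{Tori and Partitions}

\begin{defn}
Fix a lattice $\Lambda_1\subset\CC$ of covolume one. Put $\Lambda=\sqrt N\Lambda_1$ and $T=\CC/\Lambda$. A \emph{partition} divides $T$ by finitely many piecewise smooth curves into $N$ \emph{regions} of area one. Its \emph{perimeter} is the total length of the curves. The least perimeter is $P(N)$, and the \emph{excess} is $E(N)=P(N)-hN$.
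\end{defn}

\begin{defn}
The \emph{faces} of a graph on $T$ are the components of its complement. A \emph{hexagon tiling} is a trivalent graph whose faces are discs with six sides, possibly curved.
\end{defn}

Constants $C$, and those implied by $\lesssim$ and $O$, may depend on $\Lambda_1$ and on a parameter $\epsilon$ when one has been fixed. They never depend on $N$. ``Almost all $N$'' means all $N$ outside a set of density zero.

\subsection{The Honeycomb and the Mismatch}

We write a real-linear map of $\CC$ as $Fx=F^+x+F^-\bar x$, so that $\det F=|F^+|^2-|F^-|^2$. Let $\omega=e^{2\pi i/3}$ and $\OO=\ZZ[\omega]$.

\begin{defn}
The \emph{honeycomb} $\HH$ is the tiling of $\CC$ by regular hexagons of area one and side $s=h/3$. Its vertices are alternately black and white, and the edge vectors from black to white are $s\omega^k$, $k=0,1,2$. Its translation lattice is $L=s(1-\omega)\OO$, whose shortest vectors have length $2/h$.
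\end{defn}

\begin{defn}
Let $\cZ$ be the lattice of all $(z,w)\in\CC^2$ such that $z\lambda+w\bar\lambda\in L$ for every $\lambda\in\Lambda_1$. To $(z,w)\in\cZ$ we attach
\[
g(x)=\frac{zx+w\bar x}{\sqrt N},\qquad n=|z|^2-|w|^2=N\det g,\qquad j=n-N.
\]
The maps $g$ are exactly the linear maps with $g\Lambda\subset L$, and $n$ is an integer. The \emph{mismatch} $\MM(N)$ is the minimum over $\cZ$ of
\[
\frac h2|w|^2+\frac1{\pi h}\log(1+|j|).
\]
\end{defn}

\section{Existence, Regularity, and Basic Estimates}

This section quotes three known results, bounds the mismatch (Lemma \ref{round}), and sharpens Hales's inequality (Lemma \ref{gap}).

\begin{prop}[Morgan \cite{M}]\label{exist}
A perimeter-minimizing partition exists. It consists of finitely many curves of constant curvature meeting in threes, and each curve separates two different regions.
\end{prop}

Let $c$ be a closed, piecewise simple, rectifiable plane curve of length $\ell$ and signed area $A$, divided into $m\ge2$ sides by marked points, not necessarily distinct. Let $x_i$ be the signed area between the $i$th side and its chord, and let $\tilde x_i$ be its truncation to $[-\frac12,\frac12]$. With $\gamma=0.0505$, put
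\[
\Delta(c)=\ell+h\sum\tilde x_i+\gamma(m-6)-2h\min(1,A).
\]

\begin{prop}[Hales {\cite[Theorem 4]{H}}]\label{hales}
If $A\ge a_m:=2\pi/(\sqrt3m^2)$, then $\Delta(c)\ge0$, with equality only for the regular hexagon of area one.
\end{prop}

A side of length $\ell_i$ has $|x_i|\le\ell_i^2/(2\pi)$. Hence $|\tilde x_i|\le\ell_i/(2\sqrt\pi)$, and
\begin{equation}\label{crude}
\ell_i+h\tilde x_i\ge0.47\,\ell_i.
\end{equation}

\begin{prop}[M\"uller, Scardia, and Zeppieri \cite{MSZ}; \cite{FJM} when $\curl F=0$]\label{rigid}
Let $\Omega$ be a disc or a parallelogram, and let $F$ be an $L^2$ field of $2\times2$ matrices on $\Omega$ whose row-wise curl is a finite measure. Then some $R\in SO(2)$ satisfies
\[
\|F-R\|_{2}\le C\big(\|\dist(F,SO(2))\|_2+|\curl F|(\Omega)\big),
\]
where $C$ depends only on the shape of $\Omega$.
\end{prop}

\begin{lem}\label{round}
For each $c>0$ and all large $N$, some $(z,w)\in\cZ$ has $|j|\le c\sqrt N$ and $|w|\le C(c)$. In particular $\MM(N)\le\frac1{2\pi h}\log N+C$.
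\end{lem}

\begin{proof}
Fix $(z_1,w_1)\in\cZ$ with $z_1\ne0$, and let $\theta=\min(c/2,|z_1|)$. Choose $z_*$ with $|z_*|=\sqrt N$ and $\re(z_1\bar z_*)=\theta\sqrt N$. Choose $(z_0,w_0)\in\cZ$ at bounded distance from $(z_*,0)$. For bounded integers $t$, the point $(z_0,w_0)+t(z_1,w_1)$ has $j=2\sqrt N(t\theta+c_0)+O(1)$, where $c_0$ is bounded and independent of $t$. Take $t$ with $|t\theta+c_0|\le\theta/2$.
\end{proof}

Let $\zeta=e^{i\pi/3}$. The vertices of a hexagon $Q$ with straight sides can be written uniquely as $c_0+s\sum_{m=1}^5c_m\zeta^{mk}$, $0\le k\le5$. Put $\dfc Q=\per Q-2h\sqrt{|Q|}$.

\begin{lem}\label{hexagon}
As $Q$ tends to a positively oriented regular hexagon of area one,
\[
\dfc Q=(1+o(1))\,q(c_2/c_1,\dots,c_5/c_1),
\]
where $q$ is a positive definite quadratic form and $q(c_2,\dots,c_5)\ge h|c_5|^2$.
\end{lem}

\begin{proof}
By a similarity, assume $c_1=1$. The sides have lengths $s|1+y_k|$, where $y_k=\sum_{m=2}^5d_m\zeta^{(m-1)k}$ and $d_m=c_m(\zeta^m-1)/(\zeta-1)$. To second order, $\per Q=2h+\frac s2\sum_k(\im y_k)^2$. Also $|Q|=1+|c_2|^2-|c_4|^2-|c_5|^2$. Since $|d_2|^2=3|c_2|^2$, we get
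\[
q=h\Big(\tfrac12|c_2|^2+\tfrac12|d_3-\bar d_5|^2+(\im d_4)^2+|c_4|^2+|c_5|^2\Big).\qedhere
\]
\end{proof}

\begin{lem}\label{gap}
There is an absolute $\delta_0\in(0,0.2)$ with the following property. If $A\ge(1+\delta_0)^{-2}a_m$ and $\Delta(c)\le\delta_0$, then $m=6$, the curve is close to a regular hexagon of area one, and the hexagon $Q$ of its marked points satisfies
\begin{equation}\label{local}
\Delta(c)\ge\dfc Q+|A-1|+\sum x_i^2\ge0.
\end{equation}
\end{lem}

\begin{proof}
Consider a sequence of such curves with $\delta_0\to0$. By \eqref{crude}, $m$ and $\ell$ are bounded. Replace each side by the circular arc with the same endpoints and the same $x_i$. This does not increase $\Delta$. After translations, a subsequence converges to a curve with $A\ge a_m$ and $\Delta\le0$, which is a regular hexagon by Proposition \ref{hales}. The replacement therefore saved a length tending to zero, and the original curves converge too.

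An arc with chord $l$ and area $x$ has length $l+6x^2/l^3+O(x^4)$, and $6/s^3>25$. So near the regular hexagon $\ell\ge\per Q+20\sum x_i^2$. Let $X=\sum x_i$ and $y=|Q|-1=A-1-X$. Using $\sqrt{1+y}\ge1+y/2-y^2/4$,
\[
\Delta(c)\ge\dfc Q+20\sum x_i^2+h|A-1|-h(A-1)^2-hX^2.
\]
Since $hX^2\le12\sum x_i^2$ and $|A-1|$ is small, \eqref{local} follows.
\end{proof}

\section{Hexagon Tilings}\label{S:hex}

Proposition \ref{tiling} shows that the best hexagon tilings are the following ones.

\begin{defn}\label{HF}
Let $F$ be linear with $F^{-1}x=ax+b\bar x$ and $|b|<|a|/2$, and let $\eta(F)=s\bar ba/\bar a$. The \emph{lattice tiling} $\HH(F)$ is obtained from $F^{-1}\HH$ by moving the white vertices by $\eta/2$ and the black vertices by $-\eta/2$.
\end{defn}

The edge vectors of $\HH(F)$ are
\[
s\omega^k\frac{a}{|a|}\Big(|a|+\frac{2\re(\bar ab\omega^k)}{|a|}\Big).
\]
So its cells are translates of an equiangular hexagon $Q_F$ with perimeter $2h|a|$ and area $|a|^2-|b|^2$. As $F$ tends to $SO(2)$,
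\begin{equation}\label{shear}
\dfc Q_F=(h+o(1))|F^-|^2.
\end{equation}
If $(z,w)\in\cZ$ has $j=0$ and $|w|<|z|/2$, then $\HH(g)$ is a partition of $T$ with perimeter
\begin{equation}\label{latper}
h\sqrt N|z|=h\sqrt{N(N+|w|^2)}\le hN+\tfrac h2|w|^2.
\end{equation}

\begin{prop}\label{tiling}
A hexagon tiling of $T$ with $n$ faces has length at least $h\sqrt N|z|$ for some $(z,w)\in\cZ$ with $|z|^2-|w|^2=n$. If equality holds, every face has area one, and $|w|<|z|/2$, then the tiling is a translate of $\HH(g)$.
\end{prop}

\begin{proof}
The lift of the tiling to $\CC$ is combinatorially isomorphic to $\HH$, preserving orientation. Under this isomorphism $\Lambda$ acts freely on vertices, edges, and faces, hence by translations. This defines $g:\Lambda\to L$ with image of index $n$.

The vertex corresponding to $y\in\HH$ lies at $g^{-1}y$ plus a periodic displacement. So the $n$ edge vectors of the $k$th class have average $e_k=g^{-1}(s\omega^k)+\eta$, with $\eta$ independent of $k$. The length is at least
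\[
n\Big|\sum_k\bar\omega^ke_k\Big|=nh\,|(g^{-1})^+|=h\sqrt N|z|.
\]

If equality holds, each edge is straight and has the same direction as its counterpart in $\HH(g)$. For adjacent faces $f,f'$, let $t(f,f')$ be the signed distance by which the line of their common edge has moved toward $f'$. The three unit normals at a vertex sum to zero, so $t(f,f')=\phi(f)-\phi(f')$, where $\phi$ is periodic plus linear. Translating the tiling adds an arbitrary linear function to $\phi$, so we may assume $\phi$ periodic. A face where $\phi$ is largest contains its counterpart in $\HH(g)$. Since both have area one, $\phi$ takes the same value on all neighbors. Thus $\phi$ is constant.
\end{proof}

\section{The Excess of a Face}\label{S:faces}

We now apply Lemma \ref{gap} to a minimizer. As in \cite{H}, faces that are too small must first be merged with their neighbors.

\begin{prop}\label{faces}
Suppose that $N$ is large and $E(N)\le\log N$. The boundary of any minimizing partition contains a subgraph $\Gamma$ whose faces $f$ lift to the plane and carry numbers $\Delta_f\ge0$ such that:
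\begin{enumerate}
\item[(i)] $\sum_f\Delta_f\le2E(N)$;
\item[(ii)] $f$ has perimeter $O(1+\Delta_f)$;
\item[(iii)] if $\Delta_f\le\delta_0$, then $f$ is a disc with six sides, $\Delta_f=\Delta(\partial f)$, and the conclusions of Lemma \ref{gap} hold for $\partial f$.
\end{enumerate}
\end{prop}

\begin{proof}
For a subgraph with faces of areas $A_f$, let $Y=\sum_f(A_f-1)_+$. The whole boundary has $Y=0$. Choose $\Gamma$ to minimize $\operatorname{length}(\Gamma)+(1+\delta_0)hY$, and erase its vertices of degree two. No edge has the same face on both sides. Hence each face is bounded by disjoint simple closed curves, none with exactly one vertex. Deleting an edge of a face with $A_f\le1$ raises $Y$ by at most $A_f$, so each such edge has length at most $(1+\delta_0)hA_f$.

Let $\ell_f$, $m_f$, and $\chi_f$ be the perimeter, number of vertices, and Euler characteristic of $f$. On a contractible curve without vertices, mark two points, and count them as $+2$ in $m_f$ for the inner face and $-2$ for the outer face. On a noncontractible curve without vertices, set $\tilde x=0$. Define
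\[
\Delta_f=\ell_f+h\sum_{e\subset\partial f}\tilde x_e+\gamma(m_f-6\chi_f)-2h\min(1,A_f).
\]
In the sum over $f$, the terms $\tilde x_e$ cancel in pairs, and the terms $m_f-6\chi_f$ cancel by Euler's formula. Therefore
\begin{equation}\label{sum}
\sum_f\Delta_f=2\operatorname{length}(\Gamma)-2h(N-Y)\le2E(N)-2\delta_0hY.
\end{equation}
By \eqref{crude}, $\Delta_f\ge0.47\ell_f-5$. This proves (i) and (ii).

Suppose $f$ lifts to the plane. Let its outer boundary $c$ have $m$ sides and enclose area $A\ge A_f$. If $A_f\le1$, then $2\sqrt{\pi A}\le m(1+\delta_0)hA$, which says that $A\ge(1+\delta_0)^{-2}a_m$. If $A_f>1$, then $A>a_m$. So Lemma \ref{gap} applies, and $\Delta(c)\ge0$. By \eqref{crude}, $\Delta_f$ exceeds $\Delta(c)$ by at least $4\gamma>\delta_0$ for each hole. This proves $\Delta_f\ge0$ and (iii) for such faces.

A face that does not lift either has a noncontractible boundary curve or is the complement of a union of discs. If its area is at most $N/2$, then in both cases $\ell_f\gtrsim\sqrt N$, and so $\Delta_f\gtrsim\sqrt N$. At most one face has larger area. It has $\Delta_f\ge-5$ and forces $Y\ge N/2-1$. Each possibility contradicts \eqref{sum}.
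\end{proof}

\section{Partitions with Dislocations}\label{S:dis}

Propositions \ref{upper} and \ref{lower} bound the excess above and below by the mismatch.

\subsection{Inserting a Pair of Dislocations}

\begin{prop}\label{upper}
For each $\epsilon>0$, $E(N)\le(1+\epsilon)\MM(N)+C$.
\end{prop}

\begin{proof}
We may assume $N$ large. Fix a small $c>0$. By Lemma \ref{round}, the minimum defining $\MM(N)$ is attained up to $O(1)$ by a pair with $|j|\le c\sqrt N$ and $|w|^2\lesssim\log N$. Then $g$ is close to a rotation. By \eqref{latper} we may assume $j\ne0$.

\emph{Step 1: a displacement field.} Let $\beta$ be the preimage under $g$ of a shortest vector of $L$, and put
\[
U(x)=\frac1\pi\int_0^{\arg x}(\beta\cdot e^{i\theta})\,e^{i\theta}\,d\theta.
\]
This field is divergence-free and increases by $\beta$ around the origin. Its gradient has rank one, and $|(\nabla U)^-|=|\beta\cdot x|/(2\pi|x|^2)$. Choose points $x_\pm$ with $x_+-x_-$ perpendicular to $\beta$ and of length $d=|j|N/(n|\beta|)$. The field $u_0=U(x-x_+)-U(x-x_-)$ has a bounded branch off the segment $[x_-,x_+]$ that vanishes at infinity. Its flux through a large circle is $\pm|\beta|d$. Order the points so that the flux is $-jN/n$.

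Let $\chi$ be a cutoff at scale $\sqrt N$, supported in an embedded disc of $T$ and equal to one on a concentric disc that contains the segment well inside it. The function $j/n-\nabla\chi\cdot u_0$ has mean zero, so it is the Laplacian of a function $\phi$ on $T$. Put $u=\chi u_0+\nabla\phi$. Then $\dvg u=j/n$. With $r$ the distance to $\{x_+,x_-\}$, scaling gives
\[
|u|\lesssim1,\qquad|\nabla^ku|\lesssim r^{-k}\min(1,d/r)\quad(k=1,2,3).
\]
For $r\le d/2$ we have $\nabla u=\pm\nabla U+O(1/d)$. Hence
\begin{equation}\label{dipole}
\int_{r\ge1}|(\nabla u)^-|^2\le\frac{|\beta|^2}{2\pi}\log(1+|j|)+C.
\end{equation}

\emph{Step 2: correcting the Jacobian.} Take components with the second axis along $\beta$, so that $u_1$ is single-valued. Let $v=(u_1\partial_2u_2,-u_1\partial_1u_2)$. Then $\dvg v=\det\nabla u$, and $|\nabla^kv|\lesssim r^{-k-1}$ for $k\le2$. The formula $\Psi(x)=g(x-u-v)$ defines a smooth map from $T\setminus\{x_\pm\}$ to $\CC/L$. Since
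\[
d(u_1+v_1)\wedge d(u_2+v_2)=du_1\wedge du_2+d\big(v_1\,d(u_2+v_2)-v_2\,du_1\big),
\]
the pullback of the area form by $\Psi$ is $dx_1\wedge dx_2+d\alpha$, where $\alpha$ is single-valued and $|\alpha|\lesssim r^{-2}$.

\emph{Step 3: the partition.} Fix a large constant $r_*$. Where $r\ge r_*$, the derivative $F=\nabla\Psi$ is close to a rotation and $|\nabla F|\lesssim r^{-2}$. Pull back $\HH$ by $\Psi$, and keep the curved hexagons that lie in $\{r\ge r_*\}$. Each has area $1-\oint\alpha$. Move each vertex by $\pm\eta(F)/2$ as in Definition \ref{HF}. Replace each edge $e$ by the circular arc between its new endpoints for which the signed area swept out by the change is $\int_e\alpha$. Every cell now has area exactly one. The rest of $T$ lies in two discs of bounded radius and has integer area. It can be cut into unit areas by curves of bounded total length.

\emph{Step 4: the perimeter.} For affine $\Psi$, moving the vertices fixes the midpoint of each edge and sweeps out no signed area. So in general the area between a new arc and its chord is $O(r^{-2})$, and the arc exceeds its chord in length by $O(r^{-4})$. The hexagon $Q$ of the new vertices of a cell is within $O(r^{-2})$ of a translate of $Q_F$. By Lemma \ref{hexagon} and \eqref{shear}, the cell has perimeter at most
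\[
h(1+|Q|)+(1+\epsilon)h|F^-|^2+Cr^{-4}.
\]
The areas $|Q|$ sum to $N+O(1)$, so
\[
E(N)\le(1+2\epsilon)\frac h2\int_{r\ge r_*}|F^-|^2+C.
\]
Up to an error bounded in $L^2$, $F^-=g^--g^+(\nabla u)^-$. The first term has squared norm at most $|w|^2$. Since $u$ is bounded, $|\int_{r\ge r_*}\nabla u|\lesssim1+d$, so the cross term is $O(|w|)$. Now use \eqref{dipole} and $|\beta|^2=4/h^2+o(1)$, and rename $\epsilon$.
\end{proof}

\subsection{Dislocations in a Minimizer}

Fix $\epsilon\in(0,1/20)$ and a large constant $E_0$ depending on $\epsilon$ and $\Lambda_1$. Put $E=\max(E(N),E_0)$. By Lemma \ref{round} and Proposition \ref{upper}, we may take $N$ so large that $E\le\log N$. We write $X\preceq Y$ for $X\le E^CY$, with an absolute exponent $C$. We use three scales,
\[
r_0=e^{\epsilon E},\qquad r_1=r_0^2,\qquad r_2=r_0^3.
\]
Each exceeds every fixed power of $E$, and $r_2^2\le\sqrt N$. Let $\varphi_r$ be a standard mollifier supported in the disc of radius $r$.

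Take $\Gamma$ from Proposition \ref{faces}. Call a face \emph{good} if $\Delta_f\le\delta$, where $\delta\le\delta_0$ is small depending on $\epsilon$. Let $Q$ be the straight hexagon of a good face. Map $Q$ onto a cell of $\HH$ by the map $u$ that is affine on the six triangles about $c_0$. By symmetry, the gradient of $u^{-1}$ has average $x\mapsto c_1x+c_5\bar x$, up to a rotation. By change of variables, $\int_Q\nabla u$ is the adjugate of this average. Lemma \ref{hexagon} and \eqref{local} then give
\begin{equation}\label{cell}
\int_Q\dist^2(\nabla u,SO(2))\lesssim\Delta_f,\qquad
\frac1{|Q|}\Big|\int_Q(\nabla u)^-\Big|^2\le\frac{1+\epsilon}h\Delta_f.
\end{equation}
Away from the other faces, the hexagons $Q$ tile $T$. On any disc there, the maps $u$ fit together into one Lipschitz map. It is unique up to an orientation-preserving symmetry of $\HH$. The next lemma removes the rotations from this ambiguity.

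\begin{lem}\label{cores}
There are $O(E)$ disjoint closed discs, of total radius $O(E^3)$, outside which $T$ is covered by the hexagons $Q$ and $\nabla u$ has a single-valued branch.
\end{lem}

\begin{proof}
There are $O(E)$ faces that are not good, and their diameters sum to $O(E)$. Let $\sigma=E^2$. Cover their $2\sigma$-neighborhoods by discs, and merge discs that meet until they are disjoint. The total radius is $O(E^3)$.

For $x$ outside the discs, let $e(x)$ be the integral of $\dist^2(\nabla u,SO(2))$ over $B(x,\sigma)$. Then $e\lesssim E$ and $\int e\lesssim\sigma^2E$. By Proposition \ref{rigid}, the function $a=\varphi_\sigma*(\nabla u)^+$ has modulus close to one, and $|\nabla a|\lesssim\sigma^{-2}\sqrt e$. The function $a^6$ does not depend on the branch of $u$. Its argument varies by $O(E^{-1/2})$ along each boundary circle. Also $\int|\nabla a|\lesssim\sqrt{NE}/\sigma$. So for each vector of a basis of $\Lambda_1$, some closed geodesic in that direction avoids the discs and carries variation $O(\sqrt E/\sigma)$. These curves generate the first homology of the complement of the discs. Hence $a^6$ has a continuous sixth root, which selects the branch.
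\end{proof}

Call these discs \emph{cores}. Let $F$ be the branch of $\nabla u$ outside the cores, and zero inside. The integral of $F\,dx$ along a closed curve that avoids the cores lies in $L$. For the boundary of a core, we call this integral its \emph{charge}. The charges sum to zero, and $\curl F$ is a measure on the boundary circles with total variation $\preceq1$. Proposition \ref{rigid}, on a fundamental parallelogram, gives a rotation $R$ such that $G=R^{-1}F-I$ satisfies $\|G\|_2\preceq1$. Write $\langle\cdot\rangle$ for the average over $T$, and set
\[
H=\varphi_{r_0}*G-\langle G\rangle.
\]

\begin{lem}\label{linear}
We have $N|\tr\langle G\rangle|\preceq1$, $\|\tr H\|_2\preceq1/r_0$, and
\[
N|\langle F\rangle^-|^2+\int_T|H^-|^2\le\frac2h(1+2\epsilon)E.
\]
\end{lem}

\begin{proof}
Call a function \emph{negligible} if it is a sum of two parts. The first has $L^1$ norm $\preceq1$. The second is a sum of functions of mean zero, with boundedly overlapping supports of bounded diameter, whose squared $L^2$ norms have sum $\preceq1$. A negligible function $k$ satisfies $|\int k|\preceq1$ and $\|\varphi_{r_0}*k\|_2\preceq1/r_0$.

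Consider the hexagons $Q$ that do not meet the cores. The rest of $T$ has area $\preceq1$. The function $F^-$ differs by a negligible function from its averages over these hexagons. By \eqref{cell}, those averages have squared $L^2$ norm at most $2(1+\epsilon)E/h$. Since $G^-$ is a unit multiple of $F^-$, this proves the last claim.

Next, $\tr G=(\det F-1)-\det G$, and $\|\det G\|_1\preceq1$. Since $u$ maps $Q$ onto a cell of area one,
\[
\int_Q(\det F-1)=1-|Q|=(1-A_f)+\sum_{e\subset\partial f}x_e.
\]
By \eqref{local}, $\sum|1-A_f|$ and $\sum x_e^2$ are $O(E)$. Each $x_e$ appears with opposite signs in two adjacent hexagons, except next to the cores. So $\tr G$ is negligible, which proves the first two claims.
\end{proof}

Let $x_i$ be the centers of the cores. Then $\curl H=\sum\mu_i$, where $\mu_i$ is supported in $B(x_i,2r_0)$ and $\sum\|\mu_i\|_1\preceq1$. The integral of $\mu_i$ is the $i$th charge, rotated by $R^{-1}$. A \emph{cluster} is the set of cores in one component of $\bigcup B(x_i,r_1)$. Each cluster has diameter $\preceq r_1$. A set of cores is \emph{neutral} if its charges sum to zero.

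\begin{lem}\label{annulus}
Let $2r_0\le a<b\le\sqrt N/r_2$, and let $S$ be a set of cores that is not neutral, whose $\mu_i$ are supported in $B(x,a)$. Suppose that every other $\mu_i$ vanishes on $B(x,b)$. If $a\ge r_2$, neutral clusters disjoint from $S$ may be exempted from this condition. Then
\[
\int_{B(x,b)\setminus B(x,a)}|H^-|^2\ge\frac{1-\epsilon}{\pi h^2}\log\frac ba-C.
\]
\end{lem}

\begin{proof}
Assume $x=0$ and $t=\log(b/a)>2$. For a smooth function $\psi$, integration by parts gives
\begin{equation}\label{airy}
\int\curl H\cdot\nabla^\perp\psi=\int2\re\big(H^-\,\overline{(\nabla^2\psi)^-}\big)-\frac12\int\tr H\,\tr\nabla^2\psi.
\end{equation}
Take $\psi(y)=(e\cdot y)\chi(\log|y|)$ with $|e|=1/(\pi h)$. Here $\chi$ is nonincreasing, has bounded first and second derivatives, is constant below $\log a$, vanishes above $\log b$, and has slope $-1$ on $[\log a+1,\log b-1]$. Then $\nabla^2\psi$ is supported in the annulus and is $O(1/|y|)$. Where the slope is $-1$ we have $|(\nabla^2\psi)^-|=|e\times y|/|y|^2$. Hence
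\[
\int|(\nabla^2\psi)^-|^2\le\frac t{\pi h^2}+C.
\]

The total charge of $S$ has length at least $2/h$. For a suitable direction of $e$, the set $S$ therefore contributes at least $2(t-2)/(\pi h^2)$ to the left side of \eqref{airy}. The exempted clusters contribute $\preceq r_1/a$, since $\nabla^2\psi=O(1/a)$. By Lemma \ref{linear}, the last term in \eqref{airy} is $O(\sqrt t)$. Now use $|p|^2\ge2\re(p\bar q)-|q|^2$.
\end{proof}

We apply this lemma to \emph{growing discs}. Start with $K$ closed discs of a common radius $a$. Whenever two of them meet, discard one and triple the common radius. While they are disjoint, increase the radius continuously. The union of the discs only increases, so the annuli swept out are pairwise disjoint. By the time the radius reaches $b$ there have been at most $K$ stages of continuous growth. The logarithms of their growth factors sum to at least $\log(b/a)-K\log3$.

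The total number of cores may be comparable to $E$, so a single application would lose the sharp constant. We therefore grow discs twice.

\begin{lem}\label{few}
Only $O(1)$ clusters are not neutral.
\end{lem}

\begin{proof}
Take such a cluster, with $K$ cores, and grow discs about their centers from radius $2r_0$ to radius $r_1$. At each stage, the cores in some disc are not neutral. By Lemma \ref{annulus}, the integral of $|H^-|^2$ over the corresponding component of $\bigcup B(x_i,r_1)$ is at least $\epsilon E/(2\pi h^2)-CK$. The whole integral and the total number of cores are both $O(E)$. Summing over these clusters proves the lemma.
\end{proof}

\begin{prop}\label{lower}
For each $\epsilon>0$, $\MM(N)\le(1+\epsilon)E(N)+C$.
\end{prop}

\begin{proof}
Place a disc of radius $r_2$ about one core of each cluster that is not neutral. Grow these discs, counting only the charges of those clusters. Stop when the discs are disjoint and each is neutral, and let $D$ be the radius at that time. If the radius reaches $\sqrt N/r_2$ first, stop and put $D=\sqrt N/r_2$. If there are no discs, put $D=r_2$.

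The total charge is zero, so at each stage of growth at least two discs are not neutral. Lemmas \ref{annulus} and \ref{few} give
\[
\int_T|H^-|^2\ge\frac{2(1-\epsilon)}{\pi h^2}\log\frac D{r_2}-C.
\]
With Lemma \ref{linear}, and $E_0$ large, this yields
\begin{equation}\label{total}
\frac h2N|\langle F\rangle^-|^2+\frac1{\pi h}\log D\le(1+5\epsilon)E.
\end{equation}

\emph{Case 1: $D=\sqrt N/r_2$.} Then \eqref{total} and Lemma \ref{round} give $\MM(N)\le(1+6\epsilon)E+C$.

\emph{Case 2: $D<\sqrt N/r_2$.} The cores fall into $O(E)$ neutral sets, each contained in a disc of radius $D$. Let $\lambda$ be $\sqrt N$ times a vector of a fixed basis of $\Lambda_1$, and consider the closed geodesics of class $\lambda$. Along all those that avoid these discs, $\int F\,dx$ has the same value $g(\lambda)\in L$. The others form a fraction $\preceq D/\sqrt N$, and along them the integral differs from $g(\lambda)$ by at most $|\curl F|(T)\preceq1$. The average over all the geodesics is $\langle F\rangle\lambda$. So the resulting linear map $g$ sends $\Lambda$ into $L$ and satisfies
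\[
|g-\langle F\rangle|\preceq D/N.
\]
For the corresponding $(z,w)\in\cZ$ it follows that $|w|^2\le N|\langle F\rangle^-|^2+1$. Moreover $\det\langle F\rangle=1+\tr\langle G\rangle+\det\langle G\rangle$, where $N|\tr\langle G\rangle|\preceq1$ and $N|\langle G\rangle|^2\le\|G\|_2^2\preceq1$. Hence $|j|=N|\det g-1|\preceq D$. By \eqref{total}, again $\MM(N)\le(1+6\epsilon)E+C$.

Finally, $E\le E(N)+E_0$, since $E(N)\ge0$ by Proposition \ref{faces}. Rename $\epsilon$, and enlarge $C$ to cover small $N$.
\end{proof}

\section{Perimeter-Minimizing Partitions of the Flat Two-Torus}\label{S:main}

\begin{main}\label{main}
There is an absolute constant $\epsilon_0>0$ such that the following hold for every shape $\Lambda_1$ of flat two-torus.
\begin{enumerate}
\item[(i)] For each $\epsilon>0$ there is a constant $C$ such that, for all $N$,
\[
\big|P(N)-hN-\MM(N)\big|\le\epsilon\MM(N)+C.
\]
\item[(ii)] Suppose that $N$ is large and that the equation $|z|^2-|w|^2=N$ has a solution in $\cZ$ with $|w|\le\epsilon_0$. Let $w_*$ be the least value of $|w|$ among its solutions. Then
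\[
P(N)=h\sqrt{N(N+w_*^2)},
\]
and the minimizing partitions are exactly the translates of the lattice tilings $\HH(g)$ given by the solutions with $|w|=w_*$.
\end{enumerate}
\end{main}

\begin{proof}
Part (i) combines Propositions \ref{upper} and \ref{lower}.

For (ii), choose $\epsilon_0$ with $h\epsilon_0^2\le\delta_0$. By \eqref{latper}, $P(N)\le h\sqrt{N(N+w_*^2)}$ and $2E(N)\le\delta_0$. Apply Proposition \ref{faces} to any minimizer. Every face of $\Gamma$ has $\Delta_f\le\delta_0$, so $\Gamma$ is a hexagon tiling. By \eqref{local}, $\sum|A_f-1|<1$, so $\Gamma$ has exactly $N$ faces. Proposition \ref{tiling} gives a solution $(z,w)$ with
\[
P(N)\ge\operatorname{length}(\Gamma)\ge h\sqrt{N(N+|w|^2)}\ge h\sqrt{N(N+w_*^2)}.
\]
Equality must hold throughout. Thus $|w|=w_*$, and $\Gamma$ is the whole boundary, so its $N$ faces are the $N$ regions. The equality case of Proposition \ref{tiling} completes the proof.
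\end{proof}

\begin{cor}\label{every}
On every flat two-torus,
\[
P(N)\le hN+\Big(\frac1{2\pi h}+o(1)\Big)\log N,
\]
and for infinitely many $N$ every minimizer is a lattice tiling.
\end{cor}

\begin{proof}
The bound follows from Lemma \ref{round}. By Minkowski's theorem, $\cZ$ has infinitely many points with $|w|\le\epsilon_0$. Along them the integers $|z|^2-|w|^2$ tend to infinity, and Theorem \ref{main}(ii) applies.
\end{proof}

\section{How Often Hexagons Win}\label{S:arith}

\subsection{The Hexagonal Torus}

Let $\nu_1<\nu_2<\cdots$ be the \emph{norms}, that is, the positive integers $|p|^2$ with $p\in\OO$. We use two facts. The number of norms up to $X$ is asymptotic to a constant times $X/\sqrt{\log X}$ (Landau and Bernays \cite{B}). For $1\le\kappa<3/2$,
\begin{equation}\label{gaps}
\sum_{\nu_i\le X}(\nu_{i+1}-\nu_i)^\kappa\lesssim_\kappa X(\log X)^{(\kappa-1)/2}
\end{equation}
(Matom\"aki and Radziwi\l\l\ \cite{MR}).

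\begin{cor}\label{hexagonal}
On the hexagonal torus, $\Lambda_1=L$, for almost all $N$
\[
P(N)=hN+\Big(\frac1{2\pi h}+o(1)\Big)\log\log N.
\]
The number of $N\le X$ for which some minimizer is a hexagon tiling has order $X/\sqrt{\log X}$.
\end{cor}

\begin{proof}
Here $\OO\times\OO\subset\cZ$. If $(z,w)\in\cZ$, then evaluating at a generator $\lambda$ of $L$ and at $\omega\lambda$ shows that $(\omega-\bar\omega)z\in\OO$. So $3|z|^2$ is a norm or zero.

By \eqref{gaps}, almost every $N$ is within $(\log N)^{1/2+\epsilon}$ of a norm. Taking $w=0$ gives $\pi h\MM(N)\le(\frac12+\epsilon)\log\log N+C$. Conversely, suppose $\pi h\MM(N)\le(\frac12-\epsilon)\log\log N$. Since $|z|^2=N+j+|w|^2$, the integer $3N$ is then within $O((\log N)^{1/2-\epsilon})$ of a norm. Such $N$ have density zero. The first claim now follows from Theorem \ref{main}(i).

If $N$ is a large norm, Theorem \ref{main}(ii) applies with $w=0$. Conversely, suppose that a minimizer is a hexagon tiling. It has at least $N$ faces, so Proposition \ref{tiling} gives $(z,w)\in\cZ$ with $t=|z|^2-N\ge0$ and $E(N)\ge h\sqrt N(|z|-\sqrt N)$. Since $E(N)\lesssim\log N$, this implies $t\lesssim E(N)$. Subtracting an element of $\OO$ from $w$ makes $|w|\le1$, so $E(N)\lesssim1+\log(2+t)$ by Theorem \ref{main}(i). Hence $t=O(1)$, and $3N$ is at bounded distance from a norm.
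\end{proof}

\subsection{Almost Every Torus}

Let $\Lambda_1$ be a multiple of $\ZZ+\tau\ZZ$, with $\im\tau>0$. A point of $\cZ$ is given by the images of the two basis vectors, hence by a pair $(p,q)\in\OO^2$. In these terms $|w|$ is a constant times $|q-\tau p|$, and
\[
n=[p,q]:=\im(\bar pq)/\im\omega.
\]
Lemma \ref{pairs} shows that few pairs with small $w$ share a value of $n$. Call $p\in\OO$ \emph{primitive} if no rational integer greater than one divides it.

\begin{lem}\label{pairs}
Let $\mathcal K$ be a compact subset of the upper half-plane. There are $O_{\mathcal K}(R^4)$ quadruples $(p,q,p',q')\in\OO^4$ such that $p,p'$ are primitive, $R\le|p|,|p'|\le2R$, the ratios $q/p$ and $q'/p'$ lie in $\mathcal K$ and differ by at most $2/R$, and $[p,q]=[p',q']$.
\end{lem}

\begin{proof}
Write $p=dp_0$ and $p'=dp_0'$ with $p_0,p_0'$ coprime. Then $d$ is primitive. Put $k=|p_0'|^2-|p_0|^2$ and $b=qp_0'-q'p_0$, so that
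\[
\frac qp-\frac{q'}{p'}=\frac b{dp_0p_0'}.
\]
Thus $|b|\lesssim R/|d|$. The common value $[p,q]$ has order $R^2$, so the imaginary part of the left side has order $|k||d|^2/R^2$. Hence $|k|\lesssim R/|d|^2$, and for fixed $p,p'$ the number $b$ lies in a strip of width $O(|k||d|)$. Given $b$, the pair $(q,q')$ is determined up to adding $t(p_0,p_0')$, with $t\in\OO$ and $|t|\lesssim|d|$. This changes $[p,q]-[p',q']$ by $-k[d,t]$.

Suppose $k\ne0$. Then $[d,t]$ is determined, which leaves $O(1)$ choices of $t$. Since $p$ is primitive, $[p,q]-[p',q']$ maps $\OO^2$ onto $\ZZ$. It therefore induces a surjection $\OO\to\ZZ/k$, as a function of $b$. The admissible $b$ lie in its kernel, which has index $|k|$ and contains $k\OO$. They lie in a rectangle covered by $O(R/|k|)$ fundamental domains of $k\OO$, so there are $O(R)$ of them.

There are $O(\rho^2K)$ pairs $p_0,p_0'$ of size $O(\rho)$ with $0<|k|\le K$. Indeed, $k=\re(\bar uv)$ with $u=p_0'-p_0$ and $v=p_0'+p_0$. If $u$ is $m$ times a primitive element, then $k$ takes $O(K/m)$ nonzero values, each for $O(\rho m/|u|)$ choices of $v$. Now sum over $u$. So the quadruples with $k\ne0$ number
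\[
\lesssim\sum_dR\cdot\frac{R^2}{|d|^2}\cdot\frac R{|d|^2}\lesssim R^4.
\]

Suppose $k=0$. Then $p_0'$ is a unit times $\bar p_0$, and $b$ is a rational integer times $d$ times that unit. These quadruples number
\[
\lesssim\sum_{|d|\le2R}\frac{R^2}{|d|^2}\Big(1+\frac R{|d|^2}\Big)|d|^2\lesssim R^4.\qedhere
\]
\end{proof}

\begin{cor}\label{generic}
For almost every flat two-torus, the set of $N$ for which every minimizer is a lattice tiling has positive upper density.
\end{cor}

\begin{proof}
Let $\tau$ range over a compact disc in the upper half-plane. Choose $c\in(0,\frac12)$ so that $|q-\tau p|\le c$ implies $|w|\le\epsilon_0$. Let $S_1$ be the number of pairs $(p,q)$ with $p$ primitive, $R\le|p|\le2R$, and $|q-\tau p|\le c$. Let $S_2$ be the number of ordered couples of such pairs with the same value of $[p,q]$.

If $\tau\notin\mathbf Q(\omega)$, then by Weyl's criterion $\tau p$ equidistributes in $\CC/\OO$ as $p$ runs over any $m\OO$. M\"obius inversion gives $S_1\gtrsim R^2$ for large $R$. A quadruple in Lemma \ref{pairs} contributes to $S_2$ for a set of $\tau$ of area $O(R^{-2})$, so the integral of $S_2$ over $\tau$ is $O(R^2)$. By Fatou's lemma, for almost every $\tau$ we have $S_2\lesssim R^2$ along a sequence $R\to\infty$. Along that sequence, by the Cauchy--Schwarz inequality, $[p,q]$ takes at least $S_1^2/S_2\gtrsim R^2$ values. All of them have order $R^2$, and Theorem \ref{main}(ii) applies to each.
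\end{proof}

We expect the excess on a typical torus to be bounded in the following sense, in contrast with Corollary \ref{hexagonal}.

\begin{conj}
For almost every flat two-torus, the upper density of the set of $N$ with $P(N)>hN+t$ tends to zero as $t\to\infty$.
\end{conj}

By Theorem \ref{main}(i), this is a statement about the lattice $\cZ$ alone.

\end{document}
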